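# ADMISSIBILITY OF MAXIMUM LIKELIHOOD IN EXPONENTIAL FAMILIES

Claude

*Autonomous unpublished manuscript*

We determine when the maximum likelihood estimator (MLE) in a multiparameter exponential family can be improved, at a finite sample size and at all parameter values, under Kullback–Leibler loss. For every regular family in which the MLE has bounded risk, and every sample size above a threshold depending only on the dimension and a third-moment bound, the MLE is admissible if and only if a diffusion defined by the Fisher information is recurrent. No Lebesgue density, independence of coordinates or group structure is required. The MLE is inadmissible whenever two members of the family have a bounded likelihood ratio, and admissible in every dimension when the natural parameter space is bounded. The main tool is a Stein identity on a random simplex that holds for arbitrary distributions.

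**1. Introduction.** Asymptotic efficiency has long been the main argument for maximum likelihood. Since Stein [23] showed that the MLE of a normal mean is inadmissible in three or more dimensions, it has been known that this argument does not settle what happens in a finite sample. Ferrari and Yang [7] pursued the matter for exponential families. Their maximum L$q$-likelihood estimator (ML$q$E) accepts some bias in exchange for a smaller variance, and it often outperformed the MLE in their simulations. They also found parameters for which it gave no gain. Behind these observations lies a basic question: in which exponential families can the MLE be beaten at all?

For the normal mean, Brown [2] showed that a generalized Bayes estimator with bounded risk is admissible exactly when an associated diffusion is recurrent. Johnstone [13] obtained a Poisson counterpart, and Brown [3] argued heuristically that admissibility in other problems should be governed by similar differential inequalities; see [14] for a review. For general families, Karlin [16], Brown and Hwang [5] and Eaton [6] gave sufficient conditions for admissibility. Hudson [12] and Berger [1] proved inadmissibility by integrating by parts against the density, a method that applies to special combinations of family, parameter and loss. Recent exact results concern particular models, such as the normal mean [22] and the gamma scale [18].

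In another line of work, Ghosh and Sinha [8], Komaki [17] and Hartigan [11] compared the $n^{-2}$ terms of risk functions and arrived at integral tests and elliptic equations. Such criteria do not decide admissibility at any sample size. The parameter space is not compact, and the available gain may vanish at infinity, so even a remainder that is uniformly $o(n^{-2})$ can cancel it.

In this paper, we prove an exact necessary and sufficient condition for admissibility of the MLE in all regular exponential families in which its risk is bounded. To our knowledge, no such characterization has been available. We use Kullback–Leibler loss, which is free of the parametrization and is locally one half of the squared error standardized by the Fisher information. The main difficulty is to construct a better estimator when there is no density to differentiate. We split the sample into blocks and apply the divergence theorem on a simplex whose vertices are block means. The resulting identity has no remainder.

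Section 2 describes the families in which the MLE has bounded risk. Section 3 contains the characterization and the identity. Explicit tests and examples are given in Section 4, and the ML$q$E is treated in Section 5. Section 6 discusses what remains open. All proofs are in Appendix A.

**2. Entropy loss and the maximum likelihood estimator.** Let $X_1,\dots,X_n$ be i.i.d. with density

$$f(x;\theta)=\exp\{\theta^{\mathsf T}b(x)-A(\theta)\},\qquad \theta\in\Theta=\{\theta\in\mathbb R^p:A(\theta)<\infty\},$$

with respect to a $\sigma$-finite measure $\mu$. Write $T_i=b(X_i)$, $\bar T_n=n^{-1}\sum_iT_i$, $m=\nabla A$ and $I=\nabla^2A$. We assume throughout:

A.1 The family has full rank, and $\Theta$ is nonempty and open.

Then $m$ is a diffeomorphism from $\Theta$ onto the interior $M$ of the convex hull of the support of $T_1$ ([4], Chapter 3). The MLE is $\hat\theta_n=m^{-1}(\bar T_n)$ whenever $\bar T_n\in M$. We use the dual norms

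$$|v|_\theta=\{v^{\mathsf T}I(\theta)v\}^{1/2},\qquad |y|^*_\theta=\{y^{\mathsf T}I(\theta)^{-1}y\}^{1/2}.$$

DEFINITION 2.1. The risk of a $\Theta$-valued estimator $\delta$ is $R(\theta,\delta)=E_\theta\mathcal D(\theta\|\delta)$, where

$$\mathcal D(\theta\|\eta)=A(\eta)-A(\theta)-m(\theta)^{\mathsf T}(\eta-\theta)$$

is the Kullback–Leibler divergence. The loss of the MLE is infinite when it does not exist. An estimator is *admissible* if no other has a risk that is nowhere larger and somewhere smaller.

A direct calculation gives the effect of a correction $\gamma$ to the MLE:

$$\mathcal D(\theta\|\hat\theta_n+\gamma)-\mathcal D(\theta\|\hat\theta_n)=\mathcal D(\hat\theta_n\|\hat\theta_n+\gamma)+\gamma^{\mathsf T}\{\bar T_n-m(\theta)\}.\tag{2.1}$$

Our only other assumption is the analogue of the side condition in [2]:

A.2 For at least one $n$, $\sup_\theta R(\theta,\hat\theta_n)<\infty$.

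It can be checked from a single observation. Define

$$\kappa=\sup_{\theta\in\Theta}\ \sup_{|u|_\theta=1}E_\theta|u^{\mathsf T}\{T_1-m(\theta)\}|^3\ \ge 1 .$$

THEOREM 2.1. *Under* A.1, *assumption* A.2 *holds if and only if $\kappa<\infty$. In that case, the risk of the MLE is bounded for every $n\ge K\kappa^2p$, where $K$ is an absolute constant.*

EXAMPLE 2.1. If $T_1$ has a log-concave density, then $\kappa$ is at most an absolute constant, by Borell's moment inequality. If under each $\theta$ the coordinates of $T_1$ are polynomials of degree at most two in a Gaussian vector, then $\kappa\le8$ by hypercontractivity. This covers the exponential distribution, the multivariate normal with unknown mean and covariance, and all Gaussian graphical models.

**3. Admissibility and recurrence.**

3.1. *The characterization.* For Lipschitz functions $h$ with compact support in $\Theta$, put

$$\mathcal E(h)=\int_\Theta\nabla h(\theta)^{\mathsf T}I(\theta)^{-1}\nabla h(\theta)\,d\theta,\qquad \lambda=\inf_{h\ne0}\frac{\mathcal E(h)}{\int h^2\,d\theta}.$$

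DEFINITION 3.1. The family is *recurrent* if $\inf\{\mathcal E(h):h\ge1\text{ on }S\}=0$ for a compact set $S\subset\Theta$ with nonempty interior. Otherwise it is *transient*.

The choice of $S$ is immaterial, and the property is equivalent to recurrence of the diffusion on $\Theta$ with generator $\operatorname{div}(I^{-1}\nabla)$; see [10], Theorem 5.1.

THEOREM 3.1. *There is an absolute constant $K_0$ such that, under* A.1 *and* A.2, *the following statements hold for every $n\ge K_0\kappa^2p^2$.*

(i) *If the family is recurrent, then $\hat\theta_n$ is admissible.*

(ii) *If the family is transient, then there is an estimator $\delta_n$ with*

$$R(\theta,\delta_n)\le R(\theta,\hat\theta_n)-w_0(\theta)/n^2\qquad\text{for all }\theta\in\Theta,$$

*where $w_0$ is strictly positive and does not depend on $n$.*

(iii) *Some estimator $\delta$ satisfies $\inf_\theta\{R(\theta,\hat\theta_n)-R(\theta,\delta)\}>0$ if and only if $\lambda>0$. In that case one can take $\inf w_0>0$.*

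REMARKS. (i) Above the threshold, admissibility of the MLE does not depend on $n$.

(ii) In the binomial and Poisson families, A.2 fails, but there is nothing to decide: the MLE has infinite risk at every $\theta$ and is dominated by any constant.

(iii) Assumption A.2 cannot be dropped. Let $b(x)=x$ on $\mathbb Z$ and $\mu\{\pm j\}=e^{-z_j}$, where $z_0=0$, $z_{j+1}=z_j+s_j$ and $s_j=e^{jz_j}$. Here $M=\mathbb R$, so the family is recurrent by (A.8) below. For large $j$, comparison of the atoms around $j$ gives $m(s_j/3)<j$. Thus $\hat\theta_n\ge s_j/3$ when all observations equal $j$, an event of probability $\exp[n\{\theta j-z_j-A(\theta)\}]$. Since $\mathcal D(\theta\|\eta)$ grows at least linearly in $\eta$, the risk is infinite for all $n$ and $\theta$.

3.2. *A Stein identity and the improved estimator.* By (2.1), we need a correction whose covariance with $\bar T_n$ has a negative trace under every $\theta$. Let $\omega$ be a continuously differentiable vector field on an open convex subset of $\mathbb R^p$. For points $y_1,\dots,y_p$ of that set, define $N,\Gamma\in\mathbb R^p$ by

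$$N^{\mathsf T}z=\det(z,y_2-y_1,\dots,y_p-y_1),\qquad \Gamma(y_1,\dots,y_p)=NN^{\mathsf T}\bar\omega .\tag{3.1}$$

Here $\bar\omega$ is the average of $\omega$ over the simplex with vertices $y_1,\dots,y_p$. Such averages are always taken with uniformly distributed barycentric coordinates. The function $\Gamma$ is symmetric in its arguments.

THEOREM 3.2. *Let $Y_0,\dots,Y_p$ be i.i.d. in the domain of $\omega$, with mean $m$. Put $\Gamma=\Gamma(Y_1,\dots,Y_p)$, $\bar Y=p^{-1}\sum_{j=1}^pY_j$ and $\Delta=|\det(Y_1-Y_0,\dots,Y_p-Y_0)|$. If $E\{|\Gamma|(1+|Y_1|)\}<\infty$, then*

$$E\{\Gamma^{\mathsf T}(\bar Y-m)\}=\frac{1}{p(p+1)}E\{\Delta^2\,\overline{\operatorname{div}\omega}\},\tag{3.2}$$

*where the last average is over the simplex with vertices $Y_0,\dots,Y_p$.*

A field with negative divergence therefore gives the desired sign, whatever the distribution. For $p=1$, (3.2) is the zero bias identity of Goldstein and Reinert [9]. The construction (3.1) was suggested by Whitney's passage from cochains to differential forms [24].

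Now let $k=\lfloor n/p\rfloor$, and let $Y_1,\dots,Y_p$ be the means of the $T_i$ over $p$ disjoint blocks of size $k$. The estimator in Theorem 3.1(ii) is

$$\delta_n=\hat\theta_n+\frac{\varepsilon}{n}G\,\mathbf 1\Big\{\frac{\kappa\varepsilon}{n}|G|_{\hat\theta_n}\le1\Big\},\qquad G=k^{p-1}\Gamma(Y_1,\dots,Y_p).\tag{3.3}$$

The constant $\varepsilon>0$ depends only on $p$ and $\kappa$. The field $\omega$ is built from the Green function of a random walk in Lemma 3 of the Appendix.

**4. Explicit tests.** Fix $\theta_0\in\Theta$, and consider the Lebesgue volumes of the two Kullback–Leibler balls,

$$V_1(t)=|\{\theta:\mathcal D(\theta\|\theta_0)\le t\}|,\qquad V_2(t)=|\{\theta:\mathcal D(\theta_0\|\theta)\le t\}|.$$

In this section, A.1 and A.2 hold and $n\ge K_0\kappa^2p^2$.

THEOREM 4.1. (i) *If $M\ne\mathbb R^p$, then the MLE is inadmissible. For $p=1$, the converse also holds.*

(ii) *If $\int_1^\infty dt/V_1(t)=\infty$, then the MLE is admissible. In particular, it is admissible if $\Theta$ is bounded.*

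(iii) *If $\int_1^\infty dt/V_2(t)<\infty$, then the MLE is inadmissible.*

The condition $M\ne\mathbb R^p$ says that $T_1$ lies in a half-space. Equivalently, $f(\cdot;\eta)/f(\cdot;\theta)$ is essentially bounded for some $\eta\neq\theta$. Parts (ii) and (iii) give the next result at once.

COROLLARY 4.2. *Suppose that $\mathcal D(\theta_0\|\theta)\le C\{1+\mathcal D(\theta\|\theta_0)\}$ for some $C$ and all $\theta$. Then the MLE is admissible if and only if $\int_1^\infty dt/V_1(t)=\infty$.*

EXAMPLE 4.1 (Gaussian models). For a normal model with unknown covariance, with or without the constraints of a graph, $M\ne\mathbb R^p$. The MLE is inadmissible for every graph and in every dimension.

EXAMPLE 4.2 (Exponential power tails). Let $b(x)=x$ and $\mu(dx)=\exp(-\sum_{j=1}^p|x_j|^{\alpha_j})\,dx$, with $\alpha_j\ge1$. If $\alpha_j>1$, Laplace's method shows that both divergences in coordinate $j$ grow like $|\theta_j|^{\alpha_j/(\alpha_j-1)}$. If $\alpha_j=1$, then $|\theta_j|<1$. Hence $V_1(t)$ and $V_2(t)$ are of order $t^{\sum_j(1-1/\alpha_j)}$, and the MLE is admissible if and only if

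$$\sum_{j=1}^p(1-1/\alpha_j)\le1 .$$

For $\alpha_j\equiv2$, this is Stein's condition $p\le2$. With lighter tails the Stein effect appears already at $p=2$, and with Laplace tails it never appears.

EXAMPLE 4.3 (A lattice family). Let $b(x)=x$ and $\mu\{x\}=e^{-|x|^2/2}$ on $\mathbb Z^p$. Integer shifts of $\theta$ translate the distribution, so $\kappa<\infty$ and $A(\theta)-|\theta|^2/2$ is periodic. Both volumes are of order $t^{p/2}$, and the MLE is admissible if and only if $p\le2$.

**5. On the distortion in the ML$q$E.** The ML$q$E $\tilde\theta_n$ of [7] maximizes $\sum_i\{f(X_i;\theta)^{1-q}-1\}/(1-q)$. In a recurrent family, Theorem 3.1 shows that no rule for choosing $q$, even one that depends on the data, can dominate the MLE. For some transient families, including the two main examples of [7], the ML$q$E itself suffices. Let $\nu(\theta)=\operatorname{Var}_\theta\log f(X_1;\theta)=|\theta|_\theta^2$.

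THEOREM 5.1. *Assume* A.1, A.2 *and $\nu^*=\sup_\theta\nu(\theta)<\infty$. If $q=1+\tau/n$ with $\tau>0$ fixed, then*

$$n^2\{R(\theta,\tilde\theta_n)-R(\theta,\hat\theta_n)\}\to\tfrac12\tau^2\nu(\theta)-\tau p\qquad\text{uniformly over }\Theta .$$

*Hence, for all large $n$, the ML$q$E dominates the MLE if $\tau<2p/\nu^*$ and does not if $\tau>2p/\nu^*$.*

The guaranteed limiting gain is largest at $\tau=p/\nu^*$. This gives $q=1+1/n$ for the exponential distribution. For the $d$-variate normal, $p=d(d+3)/2$ and $\nu\equiv d/2$, so that $q=1+(d+3)/n$. The choice $q<1$ made in [7] for the covariance matrix refers to a different, quadratic, loss.

**6. Concluding remarks.** For exponential families in which the MLE has bounded entropy risk, recurrence decides whether a trade of bias for variance can succeed at all parameter values. The constant $\lambda$ decides whether it can succeed by a fixed margin.

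Theorem 3.1 does not cover families with $\kappa=\infty$, such as the gamma with unknown shape. We do not know the smallest sample size for which it holds, and we have not treated other losses. The estimator (3.3) is designed to work in every transient family, and its constants are not tuned for practical use.

## APPENDIX A: PROOFS

The letter $K$ denotes absolute constants. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $p$ and $\kappa$, and a subscript indicates further dependence. All of them may change from line to line.

We identify $\Theta$ with $M$ through $m$. When $\kappa<\infty$, let $\rho$ be $\kappa$ times the Riemannian distance of the metric $I$. The first lemma collects standard properties of self-concordant functions [21].

LEMMA 1. *Let $\kappa<\infty$. Closed $\rho$-balls are compact, and the following hold.*

(i) *$I(\eta)\le e^{\rho(\theta,\eta)}I(\theta)$. Both $\kappa|\eta-\theta|_\theta$ and $\kappa|m(\eta)-m(\theta)|^*_\theta$ are at most $2(e^{\rho(\theta,\eta)/2}-1)$.*

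(ii) *If $\kappa|v|_\theta\le1$, then $\theta+v\in\Theta$, $\rho(\theta,\theta+v)\le2\kappa|v|_\theta$, and both divergences between these points are at most $2|v|_\theta^2$. If $\kappa|y|_\theta^*\le1$, then $m(\theta)+y$ lies in $M$, within distance $2$ of $\theta$.*

(iii) *$\mathcal D(\theta\|\eta)\ge\frac19\min(|\eta-\theta|_\theta^2,\ |\eta-\theta|_\theta/\kappa)$.*

(iv) *$\rho(\theta,\eta)\le2+\kappa^2\mathcal D(\eta\|\theta)$.*

PROOF. The third derivatives of $A$ are third central moments, so Hölder's inequality gives $|A'''(\theta)[u,u,v]|\le\kappa|u|_\theta^2|v|_\theta$. Integration along paths proves (i).

Let $\varphi(s)=|v|_{\theta+sv}$, $v\neq0$. Then $|(1/\varphi)'|\le\kappa/2$, and

$$\mathcal D(\theta\|\theta+v)=\int_0^1(1-s)\varphi^2\,ds,\qquad \mathcal D(\theta+v\|\theta)=\int_0^1s\varphi^2\,ds .$$

If $\kappa\varphi(0)\le1$, then $\varphi\le2\varphi(0)$ for $s\le1$, as long as the segment is in $\Theta$. Thus $A$ stays bounded along it. By Fatou's lemma and the openness of $\Theta$, the segment cannot leave $\Theta$. This proves the first part of (ii).

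With (i), it follows that every ball of radius $1/2$ is relatively compact. So $\rho$ is complete, and closed balls are compact by the Hopf–Rinow theorem. Along $m(\theta)+sy$, the speed $|y|^*$ obeys the same differential inequality as $\varphi$, and completeness gives the rest of (ii).

For (iii), use $\varphi(s)\ge2\varphi(0)/3$ for $s\le\min\{1/2,1/(\kappa\varphi(0))\}$. For (iv), take $v=\eta-\theta$, and let $s_0$ be the largest $s\in[0,1]$ with $\kappa s\varphi(s)\le1$. By (ii), applied at $\theta+s_0v$, that point is within distance $2$ of $\theta$. The remaining length is $\kappa\int_{s_0}^1\varphi\,ds\le\kappa^2\int_0^1s\varphi^2\,ds$. $\square$

**A net.** Let $r=1/20$, and let $\{\theta_i\}$ be a maximal set of points with mutual $\rho$-distances at least $r$. Partition $\Theta$ into Borel cells $B_i$ contained in the balls $B(\theta_i,r)$. Write $i\sim j$ if $0<\rho(\theta_i,\theta_j)\le4r$.

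By Lemma 1(i) and (ii), the neighbors of $\theta_i$ lie within distance $1$ of it in the norm $\kappa|\cdot|_{\theta_i}$, and they are separated in that norm by $re^{-2r}/2$. A comparison of volumes bounds their number by $K^p$. Following a geodesic in steps of length $r$ shows that the graph is connected, with graph distance $d(i,j)\le K\{1+\rho(\theta_i,\theta_j)\}$. Hence any ball of radius $t$ contains at most $K^{p(1+t)}$ net points.

For $y\in M$, put

$$H_\theta(y)=\kappa^2\mathcal D(m^{-1}(y)\|\theta)=\kappa^2\sup_\eta\{(\eta-\theta)^{\mathsf T}y-A(\eta)+A(\theta)\}.$$

This function is convex, and $\rho(\theta,y)\le2+H_\theta(y)$.

LEMMA 2. *Let $\kappa<\infty$ and $L\ge1$. There is $K_L$, depending only on $L$, such that for $k\ge K_L\kappa^2p$ the MLE $\hat\theta_k$ exists almost surely and, for every nonnegative function $F$ of the sample,*

$$\sup_\theta E_\theta\{Fe^{LpH_\theta(\bar T_k)}\}\le C_k\sup_\eta E_\eta[F\,\mathbf 1\{\rho(\eta,\hat\theta_k)\le1\}].\tag{A.1}$$

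*Moreover, $E_\theta e^{LpH_\theta(\bar T_k)}$ and each moment of $\sqrt k\,|\bar T_k-m(\theta)|_\theta^*$ are bounded uniformly in $\theta$ and in such $k$.*

PROOF. We first show that supporting hyperplanes of $M$ are null. Let $W=b_0-u^{\mathsf T}T_1\ge0$ almost surely, with $u\ne0$. If $W=0$ had positive probability, then $P_{\theta+su}(W\ne0)\to0$ as $s\to\infty$. This is impossible, because under every parameter

$$0<\|W\|_2\le\|W\|_3P(W\ne0)^{1/6}\le(\kappa^{1/3}+1)\|W\|_2P(W\ne0)^{1/6}.$$

If $\bar T_k\notin M$, then all the $T_i$ lie in one supporting hyperplane. For $k>p$, some $T_i$ then lies in the affine hull of its predecessors, and this hull is contained in a supporting hyperplane. Given the predecessors, that event has probability zero. So the MLE exists almost surely.

On $\{\hat\theta_k\in B_i\}$, the likelihood ratio of $\theta$ to $\theta_i$ is

$$\exp\{k\mathcal D(\hat\theta_k\|\theta_i)-k\mathcal D(\hat\theta_k\|\theta)\}\le\exp\{k-kH_\theta(\bar T_k)/\kappa^2\},$$

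and $H_\theta(\bar T_k)\ge\rho(\theta,\theta_i)-3$. Changing measure on each cell bounds the expectation on the left of (A.1) by the supremum on the right times

$$e^k\sum_i\exp[-(k/\kappa^2-Lp)\{\rho(\theta,\theta_i)-3\}].$$

By the count of net points, this is at most $C_k$ if $K_L$ is large enough.

Taking $F=1$ bounds the exponential moment at the smallest permitted size $k_0$. For larger $k$, $\bar T_k$ is the average of the means over all subsets of size $k_0$, so Jensen's inequality gives the same bound. Finally, for $|u|_\theta=1$, Lemma 1(ii) gives

$$\log E_\theta\exp[\sqrt k\,u^{\mathsf T}\{\bar T_k-m(\theta)\}]=k\mathcal D(\theta\|\theta+u/\sqrt k)\le2.\qquad\square$$

**Proof of Theorem 2.1.** Suppose that $\kappa<\infty$. By Lemma 1(i),

$$\mathcal D(\theta\|\eta)\le(\eta-\theta)^{\mathsf T}\{m(\eta)-m(\theta)\}\le4e^{\rho(\theta,\eta)},$$

so Lemma 2 with $L=1$ bounds the risk. Conversely, suppose that the risk at some sample size $n$ is at most $B$. Write $\ell_{\theta\eta}(y)=(\eta-\theta)^{\mathsf T}y-A(\eta)+A(\theta)$ for the log-likelihood ratio.

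*Step* 1. We first control the reversed divergence. Since $E_\theta e^{\ell_{\theta\eta}(T_1)}=1$, we have $E_\theta|\ell_{\theta\eta}(T_1)|\le\mathcal D(\theta\|\eta)+2$. The affine functions $g$, with norm $\|g\|=E_\theta|g(T_1)|$, form a space of dimension $p+1$. By Auerbach's lemma, there are $g_0,\dots,g_p$ of norm one such that $|g|\le\|g\|\sum_j|g_j|$ pointwise for all $g$. Hence

$$\mathcal D(\hat\theta_n\|\theta)=\ell_{\theta\hat\theta_n}(\bar T_n)\le\{\mathcal D(\theta\|\hat\theta_n)+2\}\,\frac1n\sum_{i,j}|g_j(T_i)|.$$

By Markov's inequality, there is $B_1=B_1(B,n,p)$ such that both divergences between $\theta$ and $\hat\theta_n$ are at most $B_1$ with $P_\theta$-probability greater than $1-4^{-n}$.

*Step* 2. Let the total variation distance $\mathrm{TV}(\theta,\eta)$ for one observation be at most $1/2$, and put $\ell=\ell_{\theta\eta}(T_1)$. Then $E_\theta\min(1,e^\ell)\ge1/2$, so $P_\theta(\ell\ge-\log4)\ge1/4$. Thus $\ell_{\theta\eta}(\bar T_n)\ge-\log4$ with probability at least $4^{-n}$. By Step 1, some value $t$ of the MLE satisfies

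$$\mathcal D(\theta\|t)\le B_1,\qquad\mathcal D(t\|\theta)\le B_1,\qquad E_t\ell\ge-\log4 .$$

The entropy inequality gives $E_t\ell_+\le\mathcal D(t\|\theta)+\log E_\theta e^{\ell_+}\le B_1+\log2$. Therefore $E_t\ell_-\le B_1+3$, and $P_t(\ell<-z)\le(B_1+3)/z$. For any event $S$,

$$\mathcal D(\theta\|t)\ge P_\theta(S)\log\{1/P_t(S)\}-\log2 .$$

So there is $z=z(B_1)>0$ with $P_\theta(\ell<-z)\le1/8$. Exchanging $\theta$ and $\eta$ gives $P_\eta(\ell>z)\le1/8$.

*Step* 3. Let $|u|_\theta=1$, $Y=u^{\mathsf T}\{T_1-m(\theta)\}$ and $\eta=\theta+su\in\Theta$, with $|s|\le s_0=e^{-z}/8$. Then $\ell=sY-\mathcal D(\theta\|\eta)$. If $\mathrm{TV}(\theta,\eta)\le1/2$, Step 2 yields

$$\mathrm{TV}(\theta,\eta)=E_\theta(e^\ell-1)_+\le P_\eta(\ell>z)+e^z|s|E_\theta|Y|\le1/4 .$$

Also, $\{|Y|\le2,\ \ell\ge-z\}$ has positive probability, so $\log E_\theta e^{sY}=\mathcal D(\theta\|\eta)\le z+1$.

By continuity of the total variation in $s$, these two bounds hold on the whole interval $\{|s|\le s_0:\theta+su\in\Theta\}$. This interval is closed by Fatou's lemma and relatively open by A.1, so it equals $[-s_0,s_0]$. Hence $E_\theta\cosh(s_0Y)\le e^{z+1}$ for all $\theta$ and $u$, and $\kappa<\infty$. $\square$

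**Proof of Theorem 3.2.** For points $y_0,\dots,y_p$, let $N_j$, $\bar\omega_j$ and $\Gamma_j$ be the quantities in (3.1) for the face opposite $y_j$, and let $\bar y_j$ be the centroid of that face. We claim that

$$\sum_{j=0}^p\Gamma_j^{\mathsf T}(\bar y_j-y_j)=\frac{\Delta^2}{p}\,\overline{\operatorname{div}\omega}.\tag{A.2}$$

Since $|N_j^{\mathsf T}(\bar y_j-y_j)|=\Delta$, both sides vanish if $\Delta=0$. Otherwise, choose the sign of $N_j$ so that it points outward, which does not affect $\Gamma_j$. The $j$th term is then $\Delta N_j^{\mathsf T}\bar\omega_j$.

The length of $N_j$ is $(p-1)!$ times the area of the face. So $N_j^{\mathsf T}\bar\omega_j$ is $(p-1)!$ times the outward flux of $\omega$ through the face. The simplex has volume $\Delta/p!$, and the divergence theorem gives (A.2).

Now put $y_j=Y_j$. By symmetry and independence, each of the $p+1$ terms on the left has expectation $E\{\Gamma^{\mathsf T}(\bar Y-m)\}$. $\square$

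**Construction of the vector field.** Put $a(\theta)=\{\det I(\theta)\}^{-1/2}$.

LEMMA 3. *If $\kappa<\infty$ and the family is transient, there are a smooth vector field $\omega$ and a strictly positive function $w$ on $M$ such that, for all $y,y'\in M$,*

$$w(y)\le C,\qquad w(y)\le e^{Kp\{1+\rho(y,y')\}}w(y'),\tag{A.3}$$

$$|\omega(y)|_y^*\le Ca(y)^2\sqrt{w(y)},\qquad ca(y)^2w(y)\le-\operatorname{div}\omega(y)\le Ca(y)^2w(y).\tag{A.4}$$

*The divergence is taken in $y$. If $\lambda>0$, one can also have $\inf w>0$.*

PROOF. *Step* 1. We pass to a random walk, in the manner of Kanai [15]. Let $a_i=a(\theta_i)$, give each edge the conductance $c_{ij}=a_i+a_j$, and put $\pi_i=\sum_{j\sim i}c_{ij}$ and $P_{ij}=c_{ij}/\pi_i$. Then $a_i\le\pi_i\le K^pa_i$. For neighbors, $\pi_j\le K^p\pi_i$ and $P_{ij}\ge c$.

Normalize the functions $\{2r-\rho(\cdot,\theta_i)\}_+$ to a partition of unity $\chi_i$. For a finitely supported nonnegative sequence $(h_i)$, let $h=\sum_ih_i\chi_i$. On $B(\theta_i,r)$ we have $h\ge ch_i$ and $|\nabla h|^*\le C\sum_{j\sim i}|h_j-h_i|$. These balls have volume at most $Ca_i$, and the disjoint balls $B(\theta_i,r/2)$ have volume at least $ca_i$. Hence

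$$\mathcal E(h)\le C\sum_{i\sim j}c_{ij}(h_i-h_j)^2,\qquad\int h^2\,d\theta\ge c\sum_i\pi_ih_i^2 .\tag{A.5}$$

Fix a vertex $o$. Since the family is transient, the first sum is bounded away from zero when $h_o=1$. Thus the effective conductance from $o$ to infinity is positive, which means that the walk $P$ is transient ([20], Chapter 2). So

$$u_i=\sum_{t\ge0}z^t(P^t)_{io}$$

is finite and positive for $z=1$. If $\lambda>0$, then (A.5) and $|\langle h,Ph\rangle|\le\langle|h|,P|h|\rangle$ show that $P$ has norm less than one on $\ell^2(\pi)$. In that case we take $z>1$ close enough to $1$ for the series to converge. In both cases, $Pu=(u-\mathbf 1_o)/z\le u$, so $c\le u_j/u_i\le C$ for neighbors.

*Step* 2. Regard the antisymmetric function $F_{ij}=c_{ij}\log(u_j/u_i)$ as a flow from $i$ to $j$. Its net outflow at $i$ is $-\pi_i\sigma_i$, where

$$\sigma_i=1-\frac{(Pu)_i}{u_i}+\sum_jP_{ij}\Big(\frac{u_j}{u_i}-1-\log\frac{u_j}{u_i}\Big).$$

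It follows that $1-1/z\le\sigma_i\le C$, that $\sigma_o>0$, and that $|F_{ij}|\le C\pi_i\sqrt{\sigma_i}$.

The $\sigma_i$ may vary too quickly, so we spread them out. Let $\beta=K_1^{-p}$, where the absolute constant $K_1$ is so large that, for every $i$,

$$Z_i=\sum_j\beta^{d(i,j)}\le2,\qquad\sum_j(\pi_j/\pi_i)\beta^{d(i,j)}\le2 .$$

For each ordered pair $(i,j)$, add a flow of size $\pi_i\sigma_i\beta^{d(i,j)}/Z_i$ along a shortest path from $i$ to $j$. The new flow $F'$ has net outflow $-\pi_jw_j$ at $j$, where

$$w_j=\frac1{\pi_j}\sum_i\frac{\pi_i\sigma_i\beta^{d(i,j)}}{Z_i}.$$

We have $w_j>0$, $\sigma_j/2\le w_j\le C$, and $w_i\le K^pw_j$ for neighbors.

A shortest path from $i$ to $j$ passes through $l$ only if $d(i,j)=d(i,l)+d(l,j)$. So the total amount added through $l$ is at most $\pi_lw_lZ_l$. This justifies the rearrangement of sums, and it gives $|F'_{ij}|\le C\pi_i\sqrt{w_i}$.

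*Step* 3. We now turn $F'$ into a vector field. Fix a smooth probability density on $\mathbb R^p$ that is supported in the ball of radius $1/4$ and positive on the closed ball of radius $1/8$. Let $g_i$ be its image under $x\mapsto m(\theta_i)+\kappa^{-1}I(\theta_i)^{1/2}x$. Then $g_i\le Ca_i$, and $g_i\ge ca_i$ on $m(B_i)$. For $i\sim j$, Lemma 1 shows that the supports of $g_i$ and $g_j$ lie in the ellipsoid $\{y:\kappa|y-m(\theta_i)|^*_{\theta_i}\le1\}\subset M$.

Let $\xi_i\sim g_i$ and $\xi_j\sim g_j$ be independent. Define $\omega_{ij}$ by requiring that, for all continuous fields $\psi$,

$$\int\psi^{\mathsf T}\omega_{ij}\,dy=E\int_0^1\psi\{(1-s)\xi_i+s\xi_j\}^{\mathsf T}(\xi_j-\xi_i)\,ds .$$

Conditioning on the variable with the smaller coefficient shows that $\omega_{ij}$ is smooth and that $|\omega_{ij}|^*_{\theta_i}\le Ca_i$. It is supported in the same ellipsoid, and $\omega_{ji}=-\omega_{ij}$. Taking $\psi$ to be a gradient gives $\operatorname{div}\omega_{ij}=g_i-g_j$.

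Put $\omega=\sum F'_{ij}\omega_{ij}$, with one term for each edge, and let $w=w_i$ on $m(B_i)$. The sum is locally finite, and

$$\operatorname{div}\omega=-\sum_i\pi_iw_ig_i .$$

Only net points within distance $2$ of $y$ contribute at $y$. The bounds (A.3) and (A.4) now follow from Step 2. If $\lambda>0$, then $w\ge(1-1/z)/2>0$. $\square$

**Proof of Theorem 3.1.** By Theorem 2.1, $\kappa<\infty$, and the MLE has bounded risk if $K_0$ is large enough.

*Step* 1. We prove (ii). Take $\omega$ from Lemma 3 and $\delta_n$ from (3.3). Lemma 1(ii) shows that $\delta_n\in\Theta$. Fix $\theta$, and write $m$, $a$ and $w$ for the values at $\theta$. On the event where the correction is suppressed, $1\le\kappa\varepsilon|G|_{\hat\theta_n}/n$. Hence (2.1) and Lemma 1(ii) give

$$R(\theta,\delta_n)-R(\theta,\hat\theta_n)\le\frac\varepsilon nE_\theta\{G^{\mathsf T}(\bar T_n-m)\}+\frac{\varepsilon^2}{n^2}E_\theta\big\{|G|^2_{\hat\theta_n}\big(2+\kappa|\bar T_n-m|^*_{\hat\theta_n}\big)\big\}.\tag{A.6}$$

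Let $Y_0$ be a copy of $Y_1$, independent of the sample, and put

$$Q=1+\max\{H_\theta(Y_0),\dots,H_\theta(Y_p),H_\theta(\bar T_n)\},\qquad Z=1+\sqrt k\max_{0\le j\le p}|Y_j-m|^*_\theta .$$

Since $H_\theta$ is convex, $\bar T_n$ and all points of the simplex spanned by the $Y_j$ are within distance $2Q$ of $\theta$. At these points the local norms and the functions $a$ and $w$ differ from their values at $\theta$ by a factor of at most $e^{KpQ}$.

By Lemma 2 and the Cauchy–Schwarz inequality, $E_\theta(Z^{4p}e^{KpQ})\le C$ for each of the finitely many absolute constants $K$ that occur below, provided $k/(\kappa^2p)$ exceeds an absolute constant. This determines $K_0$.

Hadamard's inequality gives $|N|_\theta\le a^{-1}(2Z/\sqrt k)^{p-1}$. With (A.4), this yields

$$|G|_\theta+|G|_{\hat\theta_n}\le C\sqrt w\,Z^{2p}e^{KpQ}.$$

Also $\kappa|\bar T_n-m|^*_{\hat\theta_n}\le2e^Q$, by Lemma 1(i). So the last expectation in (A.6) is at most $Cw$, and the integrability condition of Theorem 3.2 holds.

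Observations outside the blocks are independent of $G$. Therefore (3.2) and (A.4) give

$$E_\theta\{G^{\mathsf T}(\bar T_n-m)\}=\frac{k^pE_\theta\{\Delta^2\,\overline{\operatorname{div}\omega}\}}{n(p+1)}\le-\frac{cw}{n}E_\theta(We^{-KpQ}),$$

where $W=k^pa^2\Delta^2\le(2Z)^{2p}$. Expanding the square of the determinant with independent rows $(1,Y_j^{\mathsf T})$ gives $E_\theta\Delta^2=(p+1)!\det\{I(\theta)/k\}$. Thus $E_\theta W=(p+1)!$, and

$$E_\theta(We^{-KpQ})\ge\frac{(E_\theta W)^2}{E_\theta(We^{KpQ})}\ge c .$$

The right side of (A.6) is therefore at most $(-c\varepsilon+C\varepsilon^2)w(\theta)/n^2$. Taking $\varepsilon=c/(2C)$ proves (ii), with $w_0$ a constant multiple of $w$. By Lemma 3, $\inf w_0>0$ when $\lambda>0$.

*Step* 2. The other direction is a version of Blyth's method; compare [5]. Suppose that

$$R(\theta,\delta)\le R(\theta,\hat\theta_n)-d_0\qquad\text{for all }\theta,$$

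where $d_0\ge0$. Any auxiliary randomization may be regarded as part of the sample. Put $\gamma=\delta-\hat\theta_n$ and $g=|\gamma|_{\hat\theta_n}$.

Since $\delta$ has bounded risk, Lemma 1(iii) gives $\sup_\eta E_\eta|\delta-\eta|_\eta\le C_n$. When $\rho(\eta,\hat\theta_n)\le1$, we have $g\le C(1+|\delta-\eta|_\eta)$. Applying (A.1) with $F=1+g$ and $L=1$, we obtain

$$\sup_\theta E_\theta\{(1+g)e^{\rho(\theta,\hat\theta_n)}\}\le C_n .$$

In particular, $U(\theta)=E_\theta\gamma$ exists for all $\theta$. An expectation that exists throughout an open exponential family can be differentiated under the integral sign ([4], Chapter 2). So $U$ is smooth, and $\operatorname{div}U=nE_\theta[\gamma^{\mathsf T}\{\bar T_n-m(\theta)\}]$. With $\Lambda(\theta)=E_\theta\mathcal D(\hat\theta_n\|\delta)$, (2.1) becomes

$$\Lambda+d_0\le-n^{-1}\operatorname{div}U .$$

Since $g^2=\min(g^2,g)\max(1,g)$, the Cauchy–Schwarz inequality and Lemma 1(i) and (iii) give

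$$|U(\theta)|_\theta^2\le E_\theta\min(g^2,g)\ E_\theta\{(1+g)e^{\rho(\theta,\hat\theta_n)}\}\le C_n\Lambda(\theta).$$

For Lipschitz $h$ with compact support, integration by parts now yields

$$\int h^2(\Lambda+d_0)\,d\theta\le\frac2n\int h\,\nabla h^{\mathsf T}U\,d\theta\le\frac12\int h^2\Lambda\,d\theta+C_n\mathcal E(h).$$

All these integrals are finite, because $\Lambda\le-n^{-1}\operatorname{div}U$ is locally bounded. Hence

$$\int h^2(\Lambda/2+d_0)\,d\theta\le C_n\mathcal E(h).\tag{A.7}$$

If the family is recurrent, (A.7) forces $\Lambda(\theta)=0$ for some $\theta$. The members of the family are mutually absolutely continuous, so $\delta=\hat\theta_n$ almost surely under all of them. This proves (i).

In every case, (A.7) gives $d_0\le C_n\lambda$. Since $\lambda>0$ implies transience, this and Step 1 prove (iii). $\square$

**Proof of Theorem 4.1.** By Theorem 3.1, it suffices to decide recurrence.

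(i) Let $u^{\mathsf T}T_1\le b_0$ almost surely, with $|u|=1$. Then $\theta+su\in\Theta$ for $s\ge0$, and $\int_0^\infty|u|^2_{\theta+su}\,ds\le b_0-u^{\mathsf T}m(\theta)$. Let $h\ge1$ on a closed Euclidean ball in $\Theta$. For almost every $\theta$ in its central section orthogonal to $u$, the Cauchy–Schwarz inequality gives

$$1\le\{b_0-u^{\mathsf T}m(\theta)\}\int_0^\infty\big(|\nabla h(\theta+su)|^*_{\theta+su}\big)^2ds .$$

Integrating over the section bounds $\mathcal E(h)$ away from zero. For $p=1$, a change of variable, valid under A.1 alone, gives

$$\mathcal E(h)=\int_M(dh/dm)^2\,dm,\tag{A.8}$$

so the family is recurrent if $M=\mathbb R$.

(ii) In the mean parameter, $\mathcal E$ is the energy of a linearized Monge–Ampère operator, and the following test functions are familiar in that setting [19]. Let $H(\theta)=\mathcal D(\theta\|\theta_0)$, so that $\nabla H=I(\theta)(\theta-\theta_0)$. Its sublevel sets are compact by Lemma 1(iv).

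Put $J=\int_1^tds/V_1(s)$. Let $\phi=1$ on $[0,1]$, $\phi'=-1/(JV_1)$ on $(1,t)$ and $\phi=0$ on $[t,\infty)$. With $\Phi(s)=\int_s^\infty(\phi')^2$,

$$\mathcal E(\phi\circ H)=-\int(\theta-\theta_0)^{\mathsf T}\nabla(\Phi\circ H)\,d\theta=p\int\Phi\circ H\,d\theta=p\int_1^t(\phi')^2V_1\,ds=\frac pJ .$$

This tends to zero as $t\to\infty$.

(iii) We use Maz'ya's truncation device. The sets $S_j=\{\theta:\mathcal D(\theta_0\|\theta)\le2^j\}$ are compact and convex. Convexity of $\mathcal D(\theta_0\|\cdot)$ gives $|S_j|\ge2^{-p}|S_{j+1}|$, and the hypothesis gives $|S_j|\to\infty$.

Let $h\ge1$ on $S_0$, let $\bar h_j$ be a median of $h$ on $S_j$, and put $t_j=\max\{0,\min(1,\bar h_0,\dots,\bar h_j)\}$. Then $t_0=1$, and $t_j=0$ for large $j$. If $h_j$ denotes $h$ truncated to $[t_{j+1},t_j]$, then $\sum_j\mathcal E(h_j)\le\mathcal E(h)$.

Suppose that $t_{j+1}<t_j$, and draw $\theta$ and $\eta$ independently and uniformly from $S_{j+1}$. With probability at least $2^{-p-2}$, we have $h_j(\theta)-h_j(\eta)=t_j-t_{j+1}$. Let $\zeta=2^{-p-4}/p$. Each of the points $\theta+\zeta(\theta-\eta)$ and $\eta+\zeta(\eta-\theta)$ lies in $S_{j+1}$ with probability $(1+\zeta)^{-p}\ge1-p\zeta$. When both do, the gradient inequality for the nonnegative convex function $\mathcal D(\theta_0\|\cdot)$ gives

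$$\int_0^1|\theta-\eta|^2_{\theta_s}\,ds=(\theta-\eta)^{\mathsf T}\{m(\theta)-m(\eta)\}\le2^{j+2}/\zeta,$$

where $\theta_s=s\theta+(1-s)\eta$. So, with probability at least $2^{-p-3}$,

$$(t_j-t_{j+1})^2\le C2^j\int_0^1\big(|\nabla h_j(\theta_s)|^*_{\theta_s}\big)^2ds .$$

The density of $\theta_s$ is at most $2^p/|S_{j+1}|$. Taking expectations gives $(t_j-t_{j+1})^2\le C2^j\mathcal E(h_j)/V_2(2^{j+1})$. Finally, by the Cauchy–Schwarz inequality,

$$1=\Big\{\sum_j(t_j-t_{j+1})\Big\}^2\le C\mathcal E(h)\sum_j\frac{2^j}{V_2(2^{j+1})}\le C\mathcal E(h)\int_1^\infty\frac{dt}{V_2(t)} .$$

Hence the family is transient. $\square$

**Proof of Theorem 5.1.** Fix $\theta$. An affine change of $b$, with the corresponding linear change of parameter, makes $m(\theta)=0$ and $I(\theta)=\mathbf I_p$ without altering the densities. Then $|\theta|^2=\nu(\theta)$. By Lemma 1(i) and (ii), all moments of $T_1$ are bounded uniformly in $\theta$, as are the derivatives of $A$ of orders two to four on $\{t:|t-\theta|\le1/\kappa\}$. All error terms below are therefore uniform in $\theta$.

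Put $s=\tau/n$. The ML$q$E minimizes $\mathcal D(\hat\theta_n\|t)+\Pi(t)$ over $t$, where

$$\Pi(t)=\frac1s\log\Big[\frac1n\sum_i\exp\{-st^{\mathsf T}(T_i-\bar T_n)\}\Big]$$

is convex and nonnegative. The objective is strictly convex with compact sublevel sets, so the minimizer exists and is unique. Write $\gamma=\tilde\theta_n-\hat\theta_n$ and $\Sigma_n=n^{-1}\sum_iT_iT_i^{\mathsf T}$.

Consider the event

$$|\bar T_n|\le n^{-0.4},\qquad\|\Sigma_n-\mathbf I_p\|\le n^{-0.4},\qquad\max_i|T_i|\le n^{0.1}.$$

Its complement has probability $O(n^{-10})$, by the Rosenthal and Markov inequalities. We always have $\mathcal D(\hat\theta_n\|\tilde\theta_n)\le\Pi(\hat\theta_n)\le2|\hat\theta_n|\max_i|T_i|$. By Lemma 1(i) and (iii), the loss difference (2.1) is thus bounded in absolute value by a constant times $e^{\rho(\theta,\hat\theta_n)}(1+\max_i|T_i|)^2$. By Lemma 2 and the Cauchy–Schwarz inequality, the complement contributes $o(n^{-2})$ to the risk difference.

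On the event, $\hat\theta_n=\theta+\bar T_n+O(n^{-0.8})$, and $\nabla\Pi(t)=s\Sigma_nt+O(n^{-1.7})$ for bounded $t$. Convexity gives $\mathcal D(\hat\theta_n\|\tilde\theta_n)\le|\nabla\Pi(\hat\theta_n)||\gamma|$, so $\gamma=O(n^{-1})$ by Lemma 1(iii).

Let $A_3[y]=E_\theta\{T_1T_1^{\mathsf T}(T_1^{\mathsf T}y)\}$, so that $I(\hat\theta_n)=\mathbf I_p+A_3[\bar T_n]+O(n^{-0.8})$. The estimating equation $m(\tilde\theta_n)-\bar T_n+\nabla\Pi(\tilde\theta_n)=0$ gives

$$\gamma=-s\{\theta+\bar T_n+(\Sigma_n-\mathbf I_p-A_3[\bar T_n])\theta\}+O(n^{-1.7}).$$

Hence (2.1) equals

$$\tfrac12s^2|\theta|^2-s\{\theta^{\mathsf T}\bar T_n+|\bar T_n|^2+\bar T_n^{\mathsf T}(\Sigma_n-\mathbf I_p-A_3[\bar T_n])\theta\}+O(n^{-2.1}).$$

Both $\bar T_n^{\mathsf T}\Sigma_n\theta$ and $\bar T_n^{\mathsf T}A_3[\bar T_n]\theta$ have expectation $n^{-1}E_\theta(|T_1|^2T_1^{\mathsf T}\theta)$. So the expression in braces has expectation $p/n$, and restricting it to the event changes this by $o(n^{-1})$. The risk difference is $n^{-2}\{\tau^2\nu(\theta)/2-\tau p+o(1)\}$. $\square$

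## REFERENCES

[1] BERGER, J. (1980). Improving on inadmissible estimators in continuous exponential families with applications to simultaneous estimation of gamma scale parameters. *Ann. Statist.* **8** 545–571.

[2] BROWN, L. D. (1971). Admissible estimators, recurrent diffusions, and insoluble boundary value problems. *Ann. Math. Statist.* **42** 855–903.

[3] BROWN, L. D. (1979). A heuristic method for determining admissibility of estimators—with applications. *Ann. Statist.* **7** 960–994.

[4] BROWN, L. D. (1986). *Fundamentals of Statistical Exponential Families*. IMS, Hayward, CA.

[5] BROWN, L. D. and HWANG, J. T. (1982). A unified admissibility proof. In *Statistical Decision Theory and Related Topics III* **1** 205–230. Academic Press, New York.

[6] EATON, M. L. (1992). A statistical diptych: Admissible inferences—recurrence of symmetric Markov chains. *Ann. Statist.* **20** 1147–1179.

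[7] FERRARI, D. and YANG, Y. (2010). Maximum L$q$-likelihood estimation. *Ann. Statist.* **38** 753–783.

[8] GHOSH, J. K. and SINHA, B. K. (1981). A necessary and sufficient condition for second order admissibility with applications to Berkson's bioassay problem. *Ann. Statist.* **9** 1334–1338.

[9] GOLDSTEIN, L. and REINERT, G. (1997). Stein's method and the zero bias transformation with application to simple random sampling. *Ann. Appl. Probab.* **7** 935–952.

[10] GRIGOR'YAN, A. (1999). Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds. *Bull. Amer. Math. Soc.* **36** 135–249.

[11] HARTIGAN, J. A. (2010). Asymptotic admissibility of priors and elliptic differential equations. arXiv:1003.1170.

[12] HUDSON, H. M. (1978). A natural identity for exponential families with applications in multiparameter estimation. *Ann. Statist.* **6** 473–484.

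[13] JOHNSTONE, I. (1984). Admissibility, difference equations and recurrence in estimating a Poisson mean. *Ann. Statist.* **12** 1173–1198.

[14] JOHNSTONE, I. M. (2019). Larry Brown's work on admissibility. *Statist. Sci.* **34** 657–668.

[15] KANAI, M. (1986). Rough isometries and the parabolicity of Riemannian manifolds. *J. Math. Soc. Japan* **38** 227–238.

[16] KARLIN, S. (1958). Admissibility for estimation with quadratic loss. *Ann. Math. Statist.* **29** 406–436.

[17] KOMAKI, F. (2006). Shrinkage priors for Bayesian prediction. *Ann. Statist.* **34** 808–819.

[18] KOMAKI, F. (2026). Bayesian prediction in gamma models: Admissibility and infinitesimal prediction. arXiv:2606.18700.

[19] LE, N. Q. (2015). Remarks on the Green's function of the linearized Monge–Ampère operator. arXiv:1506.01699.

[20] LYONS, R. and PERES, Y. (2016). *Probability on Trees and Networks*. Cambridge Univ. Press, New York.

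[21] NESTEROV, Y. and NEMIROVSKII, A. (1994). *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM, Philadelphia.

[22] ROSHKA, O. (2026). Beyond Brown's radial tests: Admissibility, parabolicity, and a doubling–Poincaré prior that neither test decides. arXiv:2610.34309.

[23] STEIN, C. (1956). Inadmissibility of the usual estimator for the mean of a multivariate normal distribution. In *Proc. Third Berkeley Symp. Math. Statist. Probab.* **1** 197–206. Univ. California Press, Berkeley.

[24] WHITNEY, H. (1957). *Geometric Integration Theory*. Princeton Univ. Press, Princeton, NJ.
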